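\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
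\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Skew}{\operatorname{Skew}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ee}{\mathrm e}
\newcommand{\ie}{\mathrm i}

\begin{document}

\title[Undecidability for $C^*$-algebras of nilpotent Lie groups]{The isomorphism problem for $C^*$-algebras of nilpotent Lie groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm can decide whether two simply connected nilpotent Lie groups, given by rational structure constants, have isomorphic $C^*$-algebras. The same is true of Morita equivalence and of homeomorphism of the unitary duals, already for two-step groups with $6$-dimensional center. Consequently nilpotent Lie groups are not determined by their $C^*$-algebras, and these algebras cannot be classified by computable invariants. The proof rests on a theorem that turns isotopies in the dual of the center into isomorphisms of group $C^*$-algebras.
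\end{abstract}

\maketitle

\section{Introduction}

How much of a Lie group survives in its unitary representation theory? For a connected simply connected nilpotent Lie group $G$, that theory is recorded, in increasing detail, by the topological space $\widehat G$, by the Morita equivalence class of $C^*(G)$, and by $C^*(G)$ itself. Two problems arise. The \emph{rigidity problem}, stated in \cite{LiLu13} and \cite{BB21}, asks whether $C^*(G)$ determines $G$. The \emph{classification problem} asks for invariants that tell when two such $C^*$-algebras are isomorphic or Morita equivalent. Rosenberg \cite[pp.~160--161]{Ro94} singles out classification up to Morita equivalence as the natural aim of the $C^*$-algebraic approach to group representations.

Belti\c t\u a and Belti\c t\u a \cite{BB21} proved that the Morita equivalence class of $C^*(G)$ determines $G$, among exponential Lie groups, in several cases. These are the groups of dimension at most~$5$, the products of Heisenberg and vector groups, the filiform groups, and the free two-step group of dimension~$6$. They later characterized the Heisenberg groups among all simply connected Lie groups \cite{BB24,BB25a}. They also found nonisomorphic $7$-dimensional nilpotent groups with homeomorphic duals \cite{BB25a}. The rigidity problem for $C^*$-algebras is listed as open in \cite{BB25b}.

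Two neighboring problems have positive answers. A nilpotent Lie algebra is determined by its enveloping algebra \cite{CPRW24}, and a finitely generated torsion-free two-step nilpotent group is determined by its $C^*$-algebra \cite{ER18}. Moreover, the dual $\widehat G$ is the explicit orbit space $\mathfrak g^*/G$, and for two-step groups $C^*(G)$ has a concrete description by operator fields \cite{LuTu11,GuLu16}. One might therefore expect an effective classification, at least in step two. We prove that there is none. The input to an algorithm will be understood as follows.

\begin{definition}
A nilpotent Lie group is \emph{rationally presented} if it is specified by the structure constants of a basis of its Lie algebra, and these constants are rational numbers.
\end{definition}

By Tarski's theorem \cite{Ta51} one can decide whether two rationally presented groups are isomorphic as Lie groups. So the difficulty described below is created entirely by the passage to representation theory.

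\subsection*{Main results and structure of this paper}
Our main theorem embeds the word problem of any finitely presented group into the isomorphism problem.

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely presented group. There is an algorithm that assigns to each word $w$ in the generators of $\Gamma$ two rationally presented two-step nilpotent Lie groups $G_w$ and $H_w$, with $6$-dimensional centers, for which the following conditions are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $w=1$ in $\Gamma$.
\item $C^*(G_w)$ and $C^*(H_w)$ are $*$-isomorphic.
\item $C^*(G_w)$ and $C^*(H_w)$ are Morita equivalent.
\item $\widehat{G_w}$ and $\widehat{H_w}$ are homeomorphic.
\end{enumerate}
\end{theorem}

There are finitely presented groups with unsolvable word problem \cite{No55,Bo59}. This leads to negative answers to both problems above.

\begin{corollary}\label{undec}
Fix $s\ge2$. For rationally presented nilpotent Lie groups of step exactly $s$, each of the following relations is undecidable: isomorphism of the $C^*$-algebras, Morita equivalence of the $C^*$-algebras, and homeomorphism of the unitary duals.
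\end{corollary}

\begin{corollary}\label{noinv}
\begin{enumerate}[{\rm(i)}]
\item Up to isomorphism, there are infinitely many pairs of nonisomorphic two-step nilpotent Lie groups with isomorphic $C^*$-algebras.
\item Let $I(G,k)$ be a computable integer-valued function of a rationally presented two-step group $G$ and of $k\in\NN$. Assume that $C^*(G)\simeq C^*(H)$ implies $I(G,k)=I(H,k)$ for all $k$. Then there are $G$ and $H$ with $I(G,k)=I(H,k)$ for all $k$ whose unitary duals are not even homeomorphic.
\end{enumerate}
\end{corollary}

Encoding words by loops goes back to Markov's work on the homeomorphism problem \cite{Ma58}. Mundici \cite{Mu04} used Markov's theorem to obtain an undecidable isomorphism problem for a class of AF algebras, whose isomorphisms are supplied by Elliott's classification. No such classification theorem is available for our algebras. The main work is therefore to construct isomorphisms between the $C^*$-algebras of different groups. We do this for the following family.

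Let $\Sph$ be the unit sphere of $\RR^6$. Fix a linear map $c$ from $\RR^6$ to the skew-symmetric $8\times8$ matrices, with integer coefficients, such that $c(\lambda)^2=-|\lambda|^2$. Multiplication by imaginary octonions provides one. A \emph{pencil} is a linear map $D\colon\RR^6\to\Hom(E,F)$, where $E$ and $F$ are finite-dimensional Euclidean spaces. On $V=(E\oplus F)\otimes\RR^8$ consider the skew-symmetric operators
\begin{equation}\label{OmegaD}
\Omega_D(\lambda)=\begin{pmatrix}0&-D(\lambda)^\top\otimes1\\ D(\lambda)\otimes1&1\otimes c(\lambda)\end{pmatrix}.
\end{equation}
Let $G_D$ be the two-step group with Lie algebra $V\oplus\RR^6$, where $\RR^6$ is central and the bracket $V\times V\to\RR^6$ is given by $\langle\lambda,[v,v']\rangle=\langle\Omega_D(\lambda)v,v'\rangle$.

\begin{definition}\label{regular}
The pencil $D$ is \emph{regular} if
$$M_D=\{\theta\in\Sph\mid\Ker D(\theta)\ne0\}$$
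is a nonempty smooth submanifold of $\Sph$ whose components have positive codimension, and the following hold for every $\theta\in M_D$:
\begin{enumerate}[(a)]
\item $\Ker D(\theta)$ is a line $\RR x$;
\item $D(\eta)x\notin\Ran D(\theta)$ for all $\eta\in T_\theta\Sph\setminus T_\theta M_D$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{flex}
Let $D_0,D_1\colon\RR^6\to\Hom(E,F)$ be regular pencils. Assume that there is a diffeomorphism $\varphi$ of $\Sph$, homotopic to the identity, with
$$\Ker D_1(\varphi(\theta))=\Ker D_0(\theta)\quad\text{for all }\theta\in\Sph.$$
Then $C^*(G_{D_0})\simeq C^*(G_{D_1})$.
\end{theorem}

Section~\ref{prelim} collects background on continuous fields and unitary duals. In Section~\ref{heis} we lift volume-preserving linear maps of phase space, symplectic or not, to automorphisms of the field of Heisenberg algebras. The method there is borrowed from the uniqueness theory for almost multiplicative maps of Dadarlat \cite{Da95} and Gong and Lin \cite{GoLi00}.

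Theorem~\ref{flex} is proved in Section~\ref{iso} and Theorem~\ref{main} in Section~\ref{word}. In that proof $M_D$ consists of a fixed hypersurface and a pair of antipodal circles, and the circles spell the word $w$ in the complement of the hypersurface. The corollaries are deduced in Section~\ref{other}.

\section{Preliminaries}\label{prelim}

\subsection{General notation and terminology}
All nilpotent Lie groups are connected and simply connected. For a finite-dimensional Euclidean space $V$, we identify the space $\Skew(V)$ of skew-symmetric operators with the space of alternating bilinear forms. For $T\in\GL(V)$ and $B\in\Skew(V)$ we put $T^*B=T^\top BT$. We write $\RR_+=(0,\infty)$. Morita equivalent $C^*$-algebras have homeomorphic spectra \cite[Cor.~3.33]{RaWi98}.

\subsection{Fields of twisted group algebras}
For $B\in\Skew(V)$ let $A(B)$ be the enveloping $C^*$-algebra of $L^1(V)$ with the operations
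$$(f*_Bg)(v)=\int_Vf(v')g(v-v')\ee^{\ie B(v',v)/2}\,dv',\qquad f^*(v)=\overline{f(-v)}.$$
Its norm satisfies $\|f\|_B\le\|f\|_1$, and $B\mapsto\|f\|_B$ is continuous for each $f\in L^1(V)$ by \cite{Ri89}. The Fourier transform identifies $A(0)$ with $C_0(V)$.

The formula $T_*f=|\det T|^{-1}f\circ T^{-1}$ defines a strongly continuous isometric action of $\GL(V)$ on $L^1(V)$. Each $T_*$ extends to a $*$-isomorphism
$$T_*\colon A(T^*B)\to A(B).$$

Let $\Omega\colon Z\to\Skew(V)$ be a continuous map on a locally compact metrizable space. A section $z\mapsto a(z)\in A(\Omega(z))$ is \emph{continuous} if for all $z_0\in Z$ and $\varepsilon>0$ there is $f\in L^1(V)$ with $\|a(z)-f\|_{\Omega(z)}<\varepsilon$ near $z_0$. The norm of a continuous section is a continuous function. The continuous sections vanishing at infinity form a $C^*$-algebra $\Ac(\Omega)$.

A family of $*$-isomorphisms $\alpha(z)\colon A(\Omega(z))\to A(\Omega'(z))$ is \emph{continuous} if it maps continuous sections to continuous sections. It suffices to test this on constant sections $f$ that span a dense subspace of $L^1(V)$. We use the following elementary facts.
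\begin{itemize}
\item Continuous families can be composed, and pulled back along continuous maps.
\item They can be inverted, since an inequality $\|\alpha(z_0)f-g\|<\varepsilon$ persists near $z_0$. So they induce isomorphisms $\Ac(\Omega)\simeq\Ac(\Omega')$.
\item If $T\colon Z\to\GL(V)$ is continuous, then so is the family $T(z)_*$.
\item One has $A(B\oplus B')=A(B)\otimes A(B')$. If $\alpha(z)$ is continuous then so is $\alpha(z)\otimes\id$, as one sees on elementary tensors.
\end{itemize}

The Fourier transform along the central subgroup $\RR^6$ gives an isomorphism (see \cite[\S1]{PaRa92})
\begin{equation}\label{groupalg}
C^*(G_D)\simeq\Ac(\Omega_D).
\end{equation}

\subsection{Unitary duals of two-step groups}

\begin{lemma}\label{dual}
Let $D,D'$ be pencils such that $\Omega_D$ and $\Omega_{D'}$ each take some invertible value. If $\widehat{G_D}$ and $\widehat{G_{D'}}$ are homeomorphic, then there is a homeomorphism $\psi$ of $\RR^6$ with
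$$\dim\Ker\Omega_{D'}(\psi(\lambda))=\dim\Ker\Omega_D(\lambda)\quad\text{for all }\lambda\in\RR^6.$$
\end{lemma}

\begin{proof}
By \cite{Br73}, $\widehat{G_D}$ is the space of coadjoint orbits
$$(\xi+\Ran\Omega_D(\lambda))\times\{\lambda\}\subseteq V\times\RR^6$$
with the quotient topology. The projection onto $\lambda$ is a continuous open surjection $\widehat{G_D}\to\RR^6$. Its fiber over $\lambda$ is homeomorphic to a vector space of dimension $\dim\Ker\Omega_D(\lambda)$.

Points in different fibers have disjoint neighborhoods. Points in the same fiber do not. Indeed, choose $\lambda_j\to\lambda$ with $\Omega_D(\lambda_j)$ invertible. Then the orbits $V\times\{\lambda_j\}$ converge to every point of the fiber over $\lambda$.

Hence a homeomorphism of the duals maps fibers onto fibers, and descends to a homeomorphism of $\RR^6$. Invariance of dimension gives the assertion.
\end{proof}

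\subsection{Stable uniqueness}
We need the following case of Dadarlat's theorem \cite[Thm.~A]{Da95}, which assumes only equality of the classes in $KL$.

\begin{theorem}\label{dad}
Let $Z$ be a compact metrizable space, $\mathcal B$ a unital $C^*$-algebra, and $\phi_0,\phi_1\colon C(Z)\to\mathcal B$ homotopic unital $*$-homomorphisms. For every finite set $\Fc\subseteq C(Z)$ and every $\varepsilon>0$ there are points $y_1,\dots,y_r\in Z$ and a unitary $u\in M_{r+1}(\mathcal B)$ such that, for all $a\in\Fc$,
$$\|u\diag(\phi_0(a),a(y_1),\dots,a(y_r))u^*-\diag(\phi_1(a),a(y_1),\dots,a(y_r))\|<\varepsilon.$$
\end{theorem}

\section{Lifting volume-preserving maps to the Heisenberg field}\label{heis}

Throughout this section $U=\RR^{2n}$ with $n\ge3$, and $\sigma=\sum dx_i\wedge dx_{n+i}$. Our goal is the following result.

\begin{proposition}\label{section}
There are a neighborhood $\mathcal O$ of $1$ in $\SL(U)$ and a continuous family
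$$\beta(S,\hbar)\in\Aut A(\hbar\sigma),\qquad(S,\hbar)\in\mathcal O\times[0,\infty),$$
with $\beta(1,\hbar)=\id$ and $\beta(S,0)=S_*$.
\end{proposition}

The Schr\"odinger representation gives an isomorphism $\pi_1$ of $A(\sigma)$ onto the algebra $\Kc$ of compact operators on $\Hc=L^2(\RR^n)$. For $\hbar>0$ put
$$\pi_\hbar=\pi_1\circ(\sqrt\hbar\,\id)_*\colon A(\hbar\sigma)\to\Kc.$$
These isomorphisms trivialize the field over $\RR_+$. Let $\hbar_j=2^{-j}$.

\begin{definition}
A map $S\in\GL(U)$ is \emph{implementable} if there are unitaries $u_j$ on $\Hc$ such that
$$\lim_{j\to\infty}\|u_j\pi_{\hbar_j}(f)u_j^*-\pi_{\hbar_j}(S_*f)\|=0\quad\text{for all }f\in L^1(U).$$
\end{definition}

The implementable maps form a group. This group contains $\Sp(U,\sigma)$, because automorphisms of $\Kc$ are given by unitaries.

\subsection{A non-symplectic implementable map}
Let $\Qc=\ell^\infty(\NN,\Kc)/c_0(\NN,\Kc)$. As $\hbar\to0$, the twisted product converges in $L^1$ to ordinary convolution. So $f\mapsto(\pi_{\hbar_j}(f))_j$ extends to a $*$-homomorphism
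$$\Phi\colon C_0(U)=A(0)\to\Qc.$$
Put $N_j=\hbar_j^{-n}$. The next lemma is a form of the Weyl law.

\begin{lemma}\label{weyl}
The following holds for a suitable normalization $|\cdot|$ of Lebesgue measure. Let $C\subseteq C'\subseteq U$, with $C$ nonempty and compact and $C'$ open and bounded. Then there are $b\in C_c(C')$ and projections $p_j\in\Kc$, with class $p\in\Qc$, such that:
\begin{enumerate}[{\rm(i)}]
\item $p\in\Qc\,\Phi(b)$;
\item $p\Phi(a)=\Phi(a)$ for every $a\in C_0(U)$ supported in $C$;
\item $|C|N_j\le\rank p_j\le|C'|N_j$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b\in C_c^\infty(C')$ with $0\le b\le1$ and $b=1$ on $C$. Choose $\tau\in(0,1)$ with $|\{b=\tau\}|=0$. Let $f$ be the Schwartz function with Fourier transform $b$, and let $p_j$ be the spectral projection of $b_j=\pi_{\hbar_j}(f)$ for $(\tau,\infty)$. Functional calculus gives (i).

Since $\Phi(b)\ge0$, we have $\|(1-p)\Phi(b)^l\|\le\tau^l$ for all $l$. This gives (ii), because $a=b^la$.

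For $g,g'\in L^1\cap L^2$ one has
$$\Tr\pi_\hbar(g)\pi_\hbar(g')=\mathrm{const}\cdot\hbar^{-n}\int g(v)g'(-v)\,dv$$
by \cite[Ch.~1]{Fo89}. The twisted powers of $f$ converge in $L^2$ to its convolution powers. So, with the right normalization, $N_j^{-1}\Tr b_j^l\to\int b^l$ for all $l\ge2$. The $b_j$ are uniformly bounded, so polynomial approximation gives $N_j^{-1}\rank p_j\to|\{b>\tau\}|$. This limit lies strictly between $|C|$ and $|C'|$, which proves (iii).
\end{proof}

\begin{lemma}\label{S0}
The involution $S_0=\diag(-1,-1,1,\dots,1)$ is implementable.
\end{lemma}

\begin{proof}
On $C_0(U)$ the map $(S_0)_*$ is $a\mapsto\check a:=a\circ S_0$. Fix a finite set $\Fc\subseteq C_c(U)$ and $\varepsilon>0$. By a diagonal argument, it suffices to find a sequence of unitaries on $\Hc$ that conjugates $\Phi(a)$ to within $8\varepsilon$ of $\Phi(\check a)$ for all $a\in\Fc$.

\emph{Step 1: stable equivalence.}
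Let $Y$ be an open ball centered at $0$ that contains the supports of the functions in $\Fc$. Let $Y^+$ be its one-point compactification. Since $\SO(2n)$ is connected, the automorphism $a\mapsto\check a$ of $C(Y^+)$ is homotopic to the identity. Theorem~\ref{dad} gives points $y_1,\dots,y_r$ and a unitary $u\in M_{r+1}(C(Y^+))$ with
\begin{equation}\label{stable}
\|u\diag(a,a(y_1),\dots,a(y_r))u^*-\diag(\check a,a(y_1),\dots,a(y_r))\|<\varepsilon
\end{equation}
for $a\in\Fc$. After a small perturbation, the $y_l$ are distinct points of $Y$. Choose disjoint open balls $Y_l\subseteq Y$ around them on which each $a\in\Fc$ oscillates by less than $\varepsilon$. Fix $\delta>0$ with $3\delta<|Y_l|$ for all $l$.

\emph{Step 2: a large diagonal summand.}
Let $0<\eta<\varepsilon$. Choose finitely many disjoint open sets $C_i'\subseteq Y$, nonempty compact sets $C_i\subseteq C_i'$ and points $z_i\in C_i$ such that:
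\begin{enumerate}[(a)]
\item $S_0$ permutes the triples $(z_i,C_i,C_i')$;
\item for all $i$ and $l$, the set $C_i'$ is contained in $Y_l$ or disjoint from it;
\item the functions $a,\check a$ ($a\in\Fc$) and the entries of $u$ oscillate by at most $\eta$ on each $C_i'$;
\item $|Y\setminus\bigcup_iC_i|<\delta$.
\end{enumerate}
To obtain them, cut $Y\cap\{x_1>0\}$ along a fine grid and along the spheres $\partial Y_l$ and $S_0\partial Y_l$, and then apply $S_0$.

Lemma~\ref{weyl}, applied to $\overline Y$ and a slightly larger ball, gives projections $P_j$ of rank at most $(|Y|+\delta)N_j$. Their class $P$ acts as a unit on $\Phi(C_0(Y))$. Thus
$$\Psi(a)=\Phi(a-a(\infty))+a(\infty)P$$
is a unital $*$-homomorphism $C(Y^+)\to P\Qc P$, and it agrees with $\Phi$ on $C_0(Y)$.

Apply the same lemma to $C_i\subseteq C_i'$ and pass to subprojections. We get $b_i\in C_c(C_i')$ and projections $p_i\in\Qc\,\Phi(b_i)$ whose representatives $p_{i,j}$ have rank exactly $\lfloor|C_i|N_j\rfloor$ for large $j$. The $p_i$ are mutually orthogonal subprojections of $P$. After perturbations that tend to zero, the same holds for the $p_{i,j}$ and $P_j$. Put
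$$p=\sum_ip_i,\qquad e=P-p,\qquad\rho(a)=\sum_ia(z_i)p_i,\qquad\Psi'(a)=e\Psi(a)e.$$
Choose $\tilde b_i\in C_c(C_i')$ with $0\le\tilde b_i\le1$ and $\tilde b_i=1$ on the support of $b_i$. Then
$$\Psi(a)p-\rho(a)=\Psi\Bigl(\sum_i(a-a(z_i))\tilde b_i\Bigr)p.$$
For the functions listed in (c) and their conjugates, this has norm at most $\eta$. For these functions we therefore have
\begin{equation}\label{split}
\|[e,\Psi(a)]\|\le2\eta,\qquad\|\Psi(a)-\Psi'(a)-\rho(a)\|\le2\eta.
\end{equation}

\emph{Step 3: absorption.}
Apply $\Psi$ to \eqref{stable} and compress by $e$. Recall that $r$ and $u$ were chosen before $\eta$. If $\eta$ is small enough, then by \eqref{split} the compression of $\Psi(u)$ is so close to a unitary $v\in M_{r+1}(e\Qc e)$ that
\begin{equation}\label{stable2}
\|v\diag(\Psi'(a),a(y_1)e,\dots,a(y_r)e)v^*-\diag(\Psi'(\check a),a(y_1)e,\dots,a(y_r)e)\|<2\varepsilon
\end{equation}
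for $a\in\Fc$.

By (d), the $j$-th representative of $e$ has rank at most $2\delta N_j+O(1)$. By (b) and (d), the $p_{i,j}$ with $C_i'\subseteq Y_l$ have total rank at least $(|Y_l|-\delta)N_j-O(1)$. The second number is the larger one for large $j$. Hence, for each $l$, there is a projection $e_l$ equivalent to $e$ which is a sum of subprojections of these $p_i$. For $a\in\Fc$, the element $\rho(a)$ is within $\varepsilon$ of
$$\sum_la(y_l)e_l+\rho(a)\Bigl(p-\sum_le_l\Bigr).$$

Identify $M_{r+1}(e\Qc e)$ with the corner of $\Qc$ defined by $e+\sum_le_l$. Then \eqref{stable2} yields a unitary of $P\Qc P$ that conjugates $\Psi'(a)+\rho(a)$ to within $4\varepsilon$ of $\Psi'(\check a)+\rho(a)$.

By (a), projections $p_i$ whose indices are exchanged by $S_0$ have the same ranks. So a unitary of $p\Qc p$ conjugates $\rho(a)$ to $\rho(\check a)$ for all $a$. Together with \eqref{split}, this gives a unitary of $P\Qc P$ that conjugates $\Phi(a)$ to within $4\varepsilon+4\eta\le8\varepsilon$ of $\Phi(\check a)$ for $a\in\Fc$. Lift it to unitaries of the matrix algebras $P_j\Kc P_j$, and extend these by the identity on $(1-P_j)\Hc$.
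\end{proof}

\subsection{Proof of Proposition~\ref{section}}
The unitaries $u_j$ found above for different $j$ are unrelated. We avoid joining them by using them only to conjugate symplectic flows. This is a fragmentation argument of the kind familiar from diffeomorphism groups.

\begin{proof}[Proof of Proposition~\ref{section}]
Let $S$ be implementable by $(u_j)_{j\ge1}$, and set $u_j=1$ for $j\le0$. Let $X_0\in\mathfrak{sp}(U,\sigma)$ and $X=SX_0S^{-1}$. We first lift the one-parameter group $\ee^{sX}$.

For $\hbar>0$ put $\gamma_j(\hbar)=\pi_\hbar^{-1}\circ\Ad(u_j)\circ\pi_\hbar$. Scalars commute with $S$, and
$$\pi_\hbar(f)=\pi_{\hbar_j}\bigl((\sqrt{\hbar/\hbar_j}\,\id)_*f\bigr).$$
Pointwise convergence of uniformly bounded maps is uniform on compact sets. It follows that
\begin{equation}\label{unif}
\|\gamma_j(\hbar)^{\pm1}f-(S^{\pm1})_*f\|_{\hbar\sigma}\to0\quad\text{as }j\to\infty,
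\end{equation}
uniformly for $\hbar\in[\hbar_j/2,2\hbar_j]$ and for $f$ in compact subsets of $L^1(U)$.

The functions $\chi_j(\hbar)=\max(0,1-|j+\log_2\hbar|)$, $j\in\ZZ$, form a partition of unity on $\RR_+$. The support of $\chi_j$ is $[\hbar_j/2,2\hbar_j]$. For $|s|\le1$ and $\hbar>0$ define
$$\beta_X(s,\hbar)=\prod_{j\in\ZZ}\gamma_j(\hbar)\circ\bigl(\ee^{s\chi_j(\hbar)X_0}\bigr)_*\circ\gamma_j(\hbar)^{-1},$$
with the factors in increasing order. The $j$-th factor is the identity when $s\chi_j(\hbar)=0$. So at most two factors are nontrivial, the family is continuous for $\hbar>0$, and $\beta_X(0,\hbar)=\id$.

By \eqref{unif}, the $j$-th factor is asymptotic to $(\ee^{s\chi_j(\hbar)X})_*$, uniformly on compact subsets of $L^1(U)$. Since $\sum_j\chi_j=1$, we obtain
$$\lim_{\hbar\to0}\ \sup_{|s|\le1}\|\beta_X(s,\hbar)f-(\ee^{sX})_*f\|_{\hbar\sigma}=0\quad\text{for all }f\in L^1(U).$$
Thus the family extends continuously by $\beta_X(s,0)=(\ee^{sX})_*$.

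The span of all such $X$ is an $\Sp(U,\sigma)$-invariant subspace of $\mathfrak{sl}(U)$. It contains $\mathfrak{sp}(U,\sigma)$ and, by Lemma~\ref{S0}, also $\mathfrak{sp}(U,S_0^*\sigma)$. These two subalgebras differ, because for $n\ge3$ the form $S_0^*\sigma$ is not proportional to $\sigma$. The module $\mathfrak{sl}(U)/\mathfrak{sp}(U,\sigma)$ is the module of primitive $2$-forms, which is irreducible. So the span is all of $\mathfrak{sl}(U)$.

Choose a basis $X_1,\dots,X_k$ of $\mathfrak{sl}(U)$ consisting of such elements. Near $1$, write $S=\ee^{s_1X_1}\cdots\ee^{s_kX_k}$ in coordinates of the second kind, and put
\[
\beta(S,\hbar)=\beta_{X_1}(s_1,\hbar)\circ\cdots\circ\beta_{X_k}(s_k,\hbar).\qedhere
\]
\end{proof}

\section{Isotopies produce isomorphisms of group $C^*$-algebras}\label{iso}

Here we prove Theorem~\ref{flex}. A continuous map $\Omega\colon\Sph\to\Skew(V)$ is always extended to $\RR^6$ by $\Omega(t\theta)=t\Omega(\theta)$ for $t\ge0$. The algebra $\Ac(\Omega)$ refers to this extension.

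\subsection{Changes of frame that depend on the direction}
A continuous map $T\colon\Sph\to\GL(V)$ identifies the fibers of $\Ac(T^*\Omega)$ and $\Ac(\Omega)$ away from the origin. In general this identification has no limit at the origin. The next notion repairs that defect.

\begin{definition}
The map $T$ is \emph{liftable} for $\Omega$ if there is a continuous family
$$\alpha(t,\theta)\in\Aut A(t\Omega(\theta)),\qquad(t,\theta)\in[0,\infty)\times\Sph,$$
with $\alpha(0,\theta)=T(\theta)_*$.
\end{definition}

For fixed $\Omega$, the liftable maps form a group.

\begin{lemma}\label{liftiso}
If $T$ is liftable for $\Omega$, then $\Ac(T^*\Omega)\simeq\Ac(\Omega)$.
\end{lemma}

\begin{proof}
The isomorphisms
$$\alpha(t,\theta)^{-1}\circ T(\theta)_*\colon A(t\,T(\theta)^*\Omega(\theta))\to A(t\Omega(\theta))$$
form a continuous family, and they equal the identity for $t=0$. Hence they descend to a family over $\RR^6$. That family is continuous at the origin because $\Sph$ is compact.
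\end{proof}

\begin{lemma}\label{local}
Let $N\subseteq\Sph$ be open, and let $V=U_\theta\oplus U_\theta'$ be a continuous $\Omega(\theta)$-orthogonal decomposition over $N$. Assume that $\dim U_\theta\ge6$ and
$$\Omega(\theta)|_{U_\theta}=q(\theta)\sigma_\theta,$$
where $q\ge0$ is continuous and $\sigma_\theta$ is a continuous field of symplectic forms. Let $X\colon N\to\End(V)$ be continuous, with $X(\theta)\in\mathfrak{sl}(U_\theta)\oplus0$.

Then there is a continuous family $\alpha(s,t,\theta)\in\Aut A(t\Omega(\theta))$ over $[0,1]\times[0,\infty)\times N$ such that $\alpha(s,0,\theta)=(\ee^{sX(\theta)})_*$, and $\alpha(s,t,\theta)=\id$ whenever $sX(\theta)=0$. In particular, if $X$ has compact support in $N$, then $\ee^X$ is liftable.
\end{lemma}

\begin{proof}
Near each point of $N$ there is a continuous frame of $V$ that is adapted to the decomposition and makes $\sigma_\theta$ the standard form. Take a locally finite partition of unity $(\chi_k)$ on $N$, with each $\chi_k$ compactly supported in the domain of such a frame.

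In that frame, and for a large integer $l=l(k)$, Proposition~\ref{section} provides the continuous family
$$\alpha_k(s,t,\theta)=\beta\bigl(\ee^{s\chi_k(\theta)X(\theta)/l},\,tq(\theta)\bigr)^l\otimes\id .$$
It is the identity where $s\chi_kX=0$, so we may extend it by the identity to all of $N$. Let $\alpha$ be the locally finite product of the $\alpha_k$, in a fixed order. The operators $\chi_k(\theta)X(\theta)$ commute, so $\alpha$ has the required value at $t=0$.
\end{proof}

From now on let $M=\{\theta\in\Sph\mid\Omega(\theta)\text{ is degenerate}\}$. We assume that $M\ne\emptyset$ and $\dim V\ge6$.

\begin{lemma}\label{vanish}
If $X\colon\Sph\to\mathfrak{sl}(V)$ is continuous and vanishes on $M$, then $\ee^X$ is liftable.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{local} with $N=\Sph\setminus M$, $U_\theta=V$ and $q=1$. We have no control of the resulting family $\alpha$ near $M$, so we switch it off there.

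Let $(f_l)_{l\ge1}$ be dense in the unit ball of $L^1(V)$. For $t\ge0$ and $\theta\notin M$ put
$$\Ec(t,\theta)=\sum_{l\ge1}2^{-l}\sup_{0\le s\le1}\|\alpha(s,t,\theta)f_l-(\ee^{sX(\theta)})_*f_l\|_{t\Omega(\theta)}.$$
This function is continuous and vanishes for $t=0$. Let $d(\theta)$ be the distance from $\theta$ to $M$, and set
$$s(t,\theta)=\max\Bigl(0,\,1-\frac{t+\Ec(t,\theta)}{d(\theta)}\Bigr).$$
Define $\tilde\alpha(t,\theta)=\alpha(s(t,\theta),t,\theta)$ for $\theta\notin M$, and $\tilde\alpha(t,\theta)=\id$ for $\theta\in M$. Then $\tilde\alpha(0,\theta)=(\ee^{X(\theta)})_*$ for all $\theta$, and $\tilde\alpha$ is continuous over $\Sph\setminus M$.

If $\tilde\alpha(t,\theta)\ne\id$, then $t+\Ec(t,\theta)<d(\theta)$. So in all cases
$$\|\tilde\alpha(t,\theta)f_l-f_l\|_{t\Omega(\theta)}\le2^ld(\theta)+\sup_{0\le s\le1}\|(\ee^{sX(\theta)})_*f_l-f_l\|_1.$$
The right-hand side tends to $0$ as $\theta$ approaches $M$. This proves continuity at the points over $M$.
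\end{proof}

\begin{proposition}\label{lift}
Assume that over a neighborhood of $M$ there is a continuous $\Omega$-orthogonal decomposition $V=K_\theta\oplus U_\theta$ with both summands of dimension at least~$6$. Assume that $\Omega|_{U_\theta}$ is nondegenerate, and that $\Omega|_{K_\theta}=q(\theta)\sigma_\theta$ with $q$ and $\sigma_\theta$ as in Lemma~\ref{local}. Give the group
$$\Gc=\{T\in C(\Sph,\SL(V))\mid T(\theta)\in\SL(K_\theta)\times\SL(U_\theta)\text{ for }\theta\in M\}$$
the uniform topology, and let $\Gc_0$ be the path component of $1$. Then every element of $\Gc_0$ is liftable.
\end{proposition}

\begin{proof}
It suffices to treat $T\in\Gc$ close to $1$. Let $X_K$ and $X_U$ be the traceless parts of the two diagonal blocks of $\log T$. Multiply both by a fixed cutoff function that equals $1$ on $M$ and has compact support in the given neighborhood. By Lemma~\ref{local}, $\ee^{X_K}$ and $\ee^{X_U}$ are liftable.

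The map $\ee^{-X_K}\ee^{-X_U}T$ is close to $1$, has determinant $1$, and equals $1$ on $M$. Its logarithm satisfies the hypothesis of Lemma~\ref{vanish}. So this map is liftable, and hence so is $T$.
\end{proof}

\subsection{Proof of Theorem~\ref{flex}}
For a symmetric operator $Q$ on $E$ and an orthogonal complex structure $J$ on $\RR^8$, define
$$\Theta(Q,J)=(-Q\otimes J)\oplus(1\otimes J)\in\Skew(V).$$
On $\Sph$ one has $c^\top=-c$ and $c^2=-1$. A direct multiplication then shows that for every pencil $D$,
\begin{equation}\label{schur}
\Omega_D=\Lambda_D^*\,\Theta(D^\top D,c)\ \text{ on }\Sph,\qquad\Lambda_D=\begin{pmatrix}1&0\\-D\otimes c&1\end{pmatrix}.
\end{equation}
In particular,
\begin{equation}\label{kernel}
\Ker\Omega_D(\lambda)=\Ker D(\lambda)\otimes\RR^8\quad\text{for }\lambda\ne0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{flex}]
Put $M=M_{D_0}$, $m=\dim E$ and $m'=\dim F$. On $\Sph$ consider
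$$Q_0=D_0^\top D_0,\qquad Q_1=(D_1^\top D_1)\circ\varphi.$$
Near $M$ the least eigenvalue $q_i$ of $Q_i$ is simple. Let $\ell_i$ be its eigenline, and let $\Delta_i>0$ be the product of the other eigenvalues. By hypothesis $\ell_0=\ell_1$ on $M$.

The form $\Omega=\Theta(Q_0,c)$ is degenerate exactly on $M$. It satisfies the hypotheses of Proposition~\ref{lift} with
$$K_\theta=\ell_0(\theta)\otimes\RR^8,\qquad U_\theta=K_\theta^\perp,\qquad q=q_0.$$
Let $\Gc_0$ be the corresponding group. We will show that both $C^*$-algebras are isomorphic to $\Ac(\Omega)$.

\emph{Step 1: adjusting $\varphi$ in the normal directions.}
Near $M$ choose locally a smooth unit vector $x(\theta)\in\ell_0(\theta)$, so that $q_0=|D_0x|^2$. The vector $D_0x$ vanishes on $M$. Its derivative at $\theta\in M$ in a direction $\eta\notin T_\theta M$ is $D_0(\eta)x+D_0(\theta)\dot x$, which is nonzero by regularity. Thus $q_0$ has positive definite Hessian on the normal bundle of $M$. The same argument applies to $q_1$, because $\varphi$ is a diffeomorphism.

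Write the points of a closed tubular neighborhood of $M$ as $(z,\tau\nu)$, with $z\in M$, $\nu$ a unit normal vector and $0\le\tau\le\varepsilon$. Then
$$q_i=H_i(z,\nu)\tau^2+O(\tau^3)$$
with $H_i$ continuous and positive. On $M$ define $r_0=(\Delta_0/\Delta_1)^{1/(m+m'-1)}$, and put $a(z,\nu)=(H_0/(r_0H_1))^{1/2}$. The formula
$$h(z,\tau\nu)=\Bigl(z,\ \frac{a\varepsilon\tau}{\varepsilon+(a-1)\tau}\,\nu\Bigr)$$
defines a homeomorphism of the tube that fixes $M$ and the boundary. Extend it by the identity to $\Sph$. It is homotopic to the identity, as one sees by replacing $a$ with $a^s$.

Replace $\varphi$ by the homeomorphism $\varphi\circ h$, and redefine $Q_1,q_1,\ell_1,\Delta_1$ accordingly. Their values on $M$ are unchanged, and now $q_0/q_1$ extends continuously to $M$ with value $r_0$. Consequently
$$r=(\det Q_0/\det Q_1)^{1/(m+m')}$$
extends to a continuous positive function on $\Sph$ that equals $r_0$ on $M$. In particular,
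\begin{equation}\label{ratio}
rq_1/q_0\to1\quad\text{on approaching }M.
\end{equation}

\emph{Step 2: comparing $Q_0$ with $rQ_1$.}
Near $M$, the rotation taking $\ell_1$ to $\ell_0$ in the plane they span is close to $1$. Multiply its logarithm by a cutoff function. This gives a continuous map $Z\colon\Sph\to\Skew(E)$ that vanishes on $M$ and satisfies $\ee^Z\ell_1=\ell_0$ near $M$. Put $Q'=\ee^Z(rQ_1)\ee^{-Z}$. For $0\le s\le1$ define, on $\Sph\setminus M$,
$$P_s=Q_0^{-1/2}\bigl((1-s)Q_0+sQ'\bigr)^{1/2}\ee^{sZ}.$$

Near $M$ both $Q_0$ and $Q'$ preserve $\ell_0$ and $\ell_0^\perp$. On $\ell_0^\perp$ they stay positive definite. On $\ell_0$ the product of the first two factors of $P_s$ is the scalar $(1-s+srq_1/q_0)^{1/2}$. By \eqref{ratio}, $P_s$ therefore extends to a continuous map $[0,1]\times\Sph\to\GL(E)$ with positive determinant. On $M$ it is the identity on $\ell_0$ and preserves $\ell_0^\perp$. Moreover
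$$P_0=1,\qquad P_1^\top Q_0P_1=rQ_1,\qquad\det P_1=r^{-m'/2},$$
where the last equality follows from the definition of $r$.

It follows that
$$T_s=(P_s\otimes1)\oplus(\det P_s)^{-1/m'}\id_{F\otimes\RR^8}$$
is a path in $\Gc$ starting at $1$. Its endpoint satisfies
\begin{equation}\label{T1}
T_1^*\Omega=r\,\Theta(Q_1,c).
\end{equation}

\emph{Step 3: conclusion.}
The maps $c\circ\varphi$ and $c$ are homotopic as maps into the space of orthogonal complex structures on $\RR^8$. Each component of that space is homogeneous under $\SO(8)$. By homotopy lifting there is a continuous map $g\colon\Sph\to\SO(8)$, homotopic to the constant $1$, with $c\circ\varphi=g^\top cg$. Clearly $1\otimes g\in\Gc_0$.

On $M$ the unipotent maps $\Lambda_{D_0}$ and $\Lambda_{D_1}\circ\varphi$ fix $K_\theta$ pointwise and preserve $U_\theta$. Shrinking their lower left blocks to zero shows that they lie in $\Gc_0$. By \eqref{schur} and \eqref{T1},
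$$\Omega_{D_0}=\Lambda_{D_0}^*\Omega,\qquad r\cdot(\Omega_{D_1}\circ\varphi)=\bigl(T_1\,(1\otimes g)\,(\Lambda_{D_1}\circ\varphi)\bigr)^*\Omega.$$
Proposition~\ref{lift} and Lemma~\ref{liftiso} now give
$$\Ac(\Omega_{D_0})\simeq\Ac(\Omega)\simeq\Ac\bigl(r\cdot(\Omega_{D_1}\circ\varphi)\bigr).$$
The last algebra is the pull-back of $\Ac(\Omega_{D_1})$ along the homeomorphism $t\theta\mapsto tr(\theta)\varphi(\theta)$ of $\RR^6$. The theorem follows from \eqref{groupalg}.
\end{proof}

\section{Application to the word problem}\label{word}

To prove Theorem~\ref{main} we need regular pencils that degenerate along a prescribed hypersurface or along a prescribed curve. For curves it is essential that the kernel lines depend only on the parameter, and not on the curve. The spaces $E$ and $F$ below have evident tensor or monomial bases, which we declare orthonormal.

\subsection{Pencils attached to hypersurfaces and to curves}

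\begin{lemma}\label{hyper}
Let $p$ be a homogeneous polynomial on $\RR^6$ of degree at least~$2$ with rational coefficients. Assume that $0$ is a regular value of $p|_{\Sph}$ and that $\Sigma=\{\theta\in\Sph\mid p(\theta)=0\}$ is nonempty. Then there is a regular pencil $D_p$ with rational coefficients and $M_{D_p}=\Sigma$.
\end{lemma}

\begin{proof}
Write $\deg p=k+1$ and $p(\lambda)=\tilde p(\lambda^{\otimes(k+1)})$, where $\tilde p$ is a rational linear form. Let $E=(\RR^6)^{\otimes k}$. Let $w_i(\lambda)$ be the map on $E$ that applies $y\mapsto\lambda\wedge y$ to the $i$-th factor. Define
$$D_p(\lambda)x=\bigl(w_1(\lambda)x,\dots,w_k(\lambda)x,\ \tilde p(\lambda\otimes x)\bigr).$$
The common kernel of the $w_i(\theta)$ is $\RR\theta^{\otimes k}$. So $M_{D_p}=\Sigma$, and the kernels are lines.

Suppose that $\theta\in\Sigma$, $\eta\in T_\theta\Sph$, and $D_p(\eta)\theta^{\otimes k}+D_p(\theta)x=0$ for some $x$. Let $\dot x$ be the derivative of $\lambda^{\otimes k}$ at $\theta$ in the direction $\eta$. Differentiating the identities $w_i(\lambda)\lambda^{\otimes k}=0$ shows that $x-\dot x\in\RR\theta^{\otimes k}$. The last component of the equation then reads $dp_\theta(\eta)=0$. Hence $\eta\in T_\theta\Sigma$.
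\end{proof}

For curves we use a matrix of Sylvester type; compare \cite{BuLu10}. Let $\Pc_j$ be the space of real binary forms of degree $j$. We recall that if $f_1,\dots,f_k\in\Pc_j$, $j\ge1$, have no common zero in $\CC P^1$, then
\begin{equation}\label{sylv}
\sum_if_i\Pc_l=\Pc_{j+l}\quad\text{for }l\ge j-1.
\end{equation}
Indeed, two generic linear combinations of the $f_i$ are coprime, so their Sylvester matrix is invertible.

Let $d\ge4$ be even. Call $\gamma\in(\Pc_d)^6$ \emph{admissible} if the vector-valued polynomial
$$\frac{\gamma(t)\wedge\gamma(t')}{t_1t_2'-t_2t_1'}$$
does not vanish for any nonzero $t,t'\in\CC^2$. This means that $\gamma$ defines an injective immersion $\CC P^1\to\CC P^5$. By elimination theory the condition is Zariski open. It is satisfied by
$$(t_1^d,\ t_1^{d-1}t_2,\ t_1t_2^{d-1},\ t_2^d,\ 0,\ 0).$$
Hence the admissible $\gamma$ with rational coefficients are dense in $(\Pc_d)^6$.

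For admissible $\gamma$, the formula $\bar\gamma([t])=\gamma(t)/|\gamma(t)|$ defines a smooth embedding $\RR P^1\to\Sph$. Its image $C_\gamma$ is disjoint from $-C_\gamma$. Let $E=\Pc_{2d-1}^*$ and $F=\Hom(\Pc_{d-1},\bigwedge^2\RR^6)$, and define a pencil by
$$(D_\gamma(\lambda)\mu)(g)=\mu\bigl((\lambda\wedge\gamma)\,g\bigr)\qquad(\mu\in E,\ g\in\Pc_{d-1}),$$
where $\mu$ acts on each component. The spaces $E$ and $F$ depend only on $d$. For $t\in\RR^2$ let $\ev_t$ denote evaluation at $t$.

\begin{lemma}\label{curve}
For admissible $\gamma$ the pencil $D_\gamma$ is regular, $M_{D_\gamma}=C_\gamma\cup-C_\gamma$, and
$$\Ker D_\gamma(\pm\bar\gamma([t]))=\RR\,\ev_t.$$
\end{lemma}

\begin{proof}
The kernel of $D_\gamma(\theta)$ is the annihilator of $I_\theta=\sum_{i<j}(\theta\wedge\gamma)_{ij}\Pc_{d-1}$. By admissibility, the components of $\theta\wedge\gamma$ have at most one common zero in $\CC P^1$, counted with multiplicity. If they have none, then $I_\theta=\Pc_{2d-1}$ by \eqref{sylv}.

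Otherwise the zero $[t]$ is real, being unique, and $\theta=\pm\bar\gamma([t])$. Write $\theta\wedge\gamma=hu$, where $h\in\Pc_1$ vanishes at $t$ and the components of $u$ have degree $d-1$ and no common zero. Then $I_\theta=h\Pc_{2d-2}$ by \eqref{sylv}, so the kernel is $\RR\,\ev_t$.

It remains to check Definition~\ref{regular}(b). Suppose that $\eta\in T_\theta\Sph$ and $D_\gamma(\eta)\ev_t+D_\gamma(\theta)\mu=0$. This means that
\begin{equation}\label{trans}
(\eta\wedge\gamma(t))\,g(t)+\mu(hug)=0\quad\text{for all }g\in\Pc_{d-1}.
\end{equation}
Take $g\in h\Pc_{d-2}$ and use \eqref{sylv} again. We find that the functional $f\mapsto\mu(hf)$ on $\Pc_{2d-2}$ vanishes on $h\Pc_{2d-3}$. It is therefore $a\cdot\ev_t$ for some $a\in\RR$, and \eqref{trans} gives
$$\eta\wedge\gamma(t)=-a\,u(t).$$
Now $u(t)=\theta\wedge\dot\gamma(t)$, where the dot is the derivative along a vector on which $h$ equals $1$. Since $\gamma(t)$ is a nonzero multiple of $\theta$, it follows that $\eta\in\RR\theta+\RR\dot\gamma(t)$. So $\eta$ is tangent to $\pm C_\gamma$.
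\end{proof}

\subsection{Construction of the groups}\label{constr}
We first fix finitely many data that depend only on $\Gamma$.

Choose a finite connected $2$-dimensional simplicial complex $L$ with base vertex $z_0$ and $\pi_1(L,z_0)=\Gamma$. Choose edge loops representing the generators. By general position, embed $L$ linearly in the hyperplane $\{\lambda_6=1\}\simeq\RR^5$, with rational vertices. Its radial projection $\bar L\subseteq\Sph$ has an open neighborhood $O\subseteq\{\theta_6>0\}$ that retracts onto $\bar L$.

By the Weierstrass theorem there is an even polynomial $p$ with rational coefficients such that
$$p<0\ \text{ on }\bar L,\qquad p>0\ \text{ on }\Sph\setminus(O\cup-O).$$
Multiplying its terms by powers of $|\lambda|^2$, we may assume that $p$ is homogeneous. By Sard's theorem, after subtracting a small rational multiple of $|\lambda|^{\deg p}$, we may assume that $0$ is a regular value of $p|_{\Sph}$.

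Let $\Sigma$ and $D_p$ be as in Lemma~\ref{hyper}, and let $W$ be the component of $\Sph\setminus\Sigma$ that contains $\bar L$. Then $W\subseteq O$. Hence $W\cap-W=\emptyset$, and the homomorphism $\Gamma=\pi_1(\bar L)\to\pi_1(W)$ is injective. Finally, fix a rational $\varepsilon\in(0,1)$ such that the $\varepsilon$-neighborhood of $L$ in $\RR^6$ projects radially into $W$.

Now let a word $w$ be given. Identify $\RR P^1$ with the boundary of the square $[-1,1]^2$ modulo $\pm1$. Write down the edge loop $\omega_w\colon\RR P^1\to L$ of $w$ as a piecewise linear map with rational breakpoints. Search through all even $d\ge4$ and all pairs $\gamma,\gamma'\in(\Pc_d)^6$ with rational coefficients, until both are admissible and
\begin{equation}\label{approx}
\bigl||t|^{-d}\gamma(t)-\omega_w([t])\bigr|<\varepsilon,\qquad\bigl||t|^{-d}\gamma'(t)-z_0\bigr|<\varepsilon\qquad(t\in\RR^2\setminus\{0\}).
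\end{equation}
These conditions are first-order statements about real numbers, so they can be checked by Tarski's algorithm \cite{Ta51}. The search terminates. Indeed, the Weierstrass theorem gives solutions of \eqref{approx} for all large even $d$, these solutions form an open set, and the admissible rational tuples are dense.

Put
$$D_0=D_p\oplus D_\gamma,\qquad D_1=D_p\oplus D_{\gamma'},\qquad G_w=G_{D_0},\qquad H_w=G_{D_1}.$$
The circles $C_\gamma$ and $C_{\gamma'}$ lie in $W$, so they and their antipodes avoid $\Sigma$. Hence $D_0$ and $D_1$ are regular pencils between the same two spaces, and
$$M_{D_0}=\Sigma\sqcup C_\gamma\sqcup-C_\gamma,\qquad M_{D_1}=\Sigma\sqcup C_{\gamma'}\sqcup-C_{\gamma'}.$$
The rational structure constants of $G_w$ and $H_w$ can be read off from \eqref{OmegaD}. By \eqref{kernel}, $\Omega_{D_0}$ and $\Omega_{D_1}$ take invertible values. So both groups are two-step with center $\RR^6$.

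Straight-line homotopies in \eqref{approx} show that $\bar\gamma$ is homotopic in $W$ to the projection of $\omega_w$, and that $\bar\gamma'$ is null-homotopic in $W$. Since $\Gamma$ injects into $\pi_1(W)$,
\begin{equation}\label{null}
w=1\text{ in }\Gamma\iff\bar\gamma\text{ is null-homotopic in }W.
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) hold for all groups.

(i)$\Rightarrow$(ii). By \eqref{null}, the embeddings $\bar\gamma,\bar\gamma'\colon\RR P^1\to W$ are homotopic. Homotopic embeddings of a circle in a manifold of dimension at least~$4$ are smoothly isotopic, by general position. The isotopy extension theorem \cite[Ch.~8]{Hi76} then gives a diffeomorphism $\varphi$ of $W$ with $\varphi\circ\bar\gamma=\bar\gamma'$, joined to the identity by a compactly supported isotopy.

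Extend $\varphi$ to $-W$ by $\varphi(-\theta)=-\varphi(\theta)$, and by the identity to the rest of $\Sph$. We compare the kernels of $D_0(\theta)$ and $D_1(\varphi(\theta))$.
\begin{itemize}
\item For $\theta\in\Sigma$, both equal $\Ker D_p(\theta)\oplus0$.
\item For $\theta=\pm\bar\gamma([t])$, both equal $0\oplus\RR\,\ev_t$, by Lemma~\ref{curve}.
\item For all other $\theta$, both are zero.
\end{itemize}
Theorem~\ref{flex} gives $C^*(G_w)\simeq C^*(H_w)$.

(iv)$\Rightarrow$(i). By \eqref{kernel}, the dimension of $\Ker\Omega_{D_i}(\lambda)$ is $\dim V>8$ for $\lambda=0$. It is $8$ for $\lambda\in\RR_+M_{D_i}$, and $0$ for all other $\lambda$. So Lemma~\ref{dual} gives a homeomorphism $\psi$ of $\RR^6$ that fixes $0$ and maps $\RR_+M_{D_0}$ onto $\RR_+M_{D_1}$.

The components of these cones are manifolds, of dimension $5$ over $\Sigma$ and of dimension $2$ over the circles. Therefore $\psi$ preserves $\RR_+\Sigma$, and it maps $\RR_+C_\gamma$ onto one of the cylinders $\pm\RR_+C_{\gamma'}$. In particular it restricts to a homeomorphism of $\RR_+(\Sph\setminus\Sigma)$.

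The inclusions of both cylinders $\pm\RR_+C_{\gamma'}$ in that space are null-homotopic. Hence so is the inclusion of $\RR_+C_\gamma$. Projecting radially, we see that $\bar\gamma$ is null-homotopic in $W$. By \eqref{null}, $w=1$.
\end{proof}

\section{Other consequences}\label{other}

In this section $\Gamma$ is a finitely presented group with unsolvable word problem.

\subsection{Groups of higher step}

\begin{proof}[Proof of Corollary~\ref{undec}]
For $s=2$ this is immediate from Theorem~\ref{main}. Let $s\ge3$ and $n=s-1$. We use the group $H_{n,n}$ considered in \cite[\S6]{BB21}. Its Lie algebra has a basis $X_1,\dots,X_n,Y_0,\dots,Y_n$, with nonzero brackets $[X_i,Y_j]=Y_{i+j}$ for $i+j\le n$. It has step $s$.

If a functional $\xi$ has $\mu:=\xi(Y_n)\ne0$, then the matrix $(\xi([X_i,Y_j]))_{1\le i\le n,\,0\le j<n}$ is anti-triangular and invertible. So each hyperplane $\{\xi(Y_n)=\mu\}$ with $\mu\ne0$ is a single coadjoint orbit. The orbits with $\mu=0$ form the dual of a nonabelian nilpotent quotient of $H_{n,n}$. That dual is not Hausdorff, since the quotient maps onto a product of a Heisenberg group and a vector group.

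Consider $G_w\times H_{n,n}$ and $H_w\times H_{n,n}$. If $w=1$, their $C^*$-algebras are isomorphic, being tensor products of isomorphic factors.

Conversely, suppose that their duals are homeomorphic, and project each dual onto the parameters $(\lambda,\mu)\in\RR^6\times\RR$. For a dense set of $(\lambda,\mu)$, the functionals with these parameters form a single orbit. As in Lemma~\ref{dual}, the homeomorphism therefore descends to $\RR^6\times\RR$ and maps fibers homeomorphically onto fibers. A fiber is Hausdorff exactly when $\mu\ne0$, and then it is a vector space of dimension $\dim\Ker\Omega_{D_i}(\lambda)$.

We thus obtain a homeomorphism of $\RR^6\times(\RR\setminus\{0\})$ that preserves these dimensions. The proof of (iv)$\Rightarrow$(i), with all sets multiplied by $\RR\setminus\{0\}$, gives $w=1$. So each of the three relations holds for this pair exactly when $w=1$.
\end{proof}

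\subsection{Failure of rigidity and of computable classification}

\begin{proof}[Proof of Corollary~\ref{noinv}]
(i) Suppose that the pairs $(G_w,H_w)$ with $w=1$ and $G_w\not\simeq H_w$ fall into finitely many isomorphism classes, and fix representatives. By Theorem~\ref{main}, $w=1$ if and only if either $G_w\simeq H_w$, or $(G_w,H_w)$ is isomorphic to one of the representatives. Isomorphism of real Lie algebras with rational structure constants is decidable by \cite{Ta51}. This would solve the word problem of $\Gamma$, a contradiction.

(ii) If the assertion fails, then $w\ne1$ if and only if $I(G_w,k)\ne I(H_w,k)$ for some $k$. The set of nontrivial words is then recursively enumerable. The set of trivial words is recursively enumerable too, so the word problem would again be solvable.
\end{proof}

\begin{remark}
The centers of $G_w$ and $H_w$ have fixed dimension, but the dimension of the groups grows with the degree $d$ found in Subsection~\ref{constr}. We do not know whether isomorphism of the $C^*$-algebras is decidable for groups of any one fixed large dimension.
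\end{remark}

\end{document}
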